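\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{main}{Main Theorem}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb C}
\newcommand{\bK}{\mathbb K}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\ru}[1]{\lceil #1\rceil}
\newcommand{\rd}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Anticanonical volumes of weak Fano fourfolds]{The optimal bound for anticanonical volumes of canonical weak Fano fourfolds}
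\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every weak Fano fourfold $X$ with canonical singularities satisfies $(-K_X)^4\leq3528$, with equality exactly when its anticanonical model is $\bP(1,1,12,28,42)$. No assumption is made on the Gorenstein index or the Picard rank.
\end{abstract}
\maketitle

\section{Introduction}
We work over $\bC$.

\begin{definition}
A normal projective variety $X$ is weak Fano if $-K_X$ is $\bQ$-Cartier, nef and big. Its anticanonical volume is $(-K_X)^{\dim X}$, and its anticanonical model is $\mathrm{Proj}\bigoplus_{m\geq0}H^0(X,-mK_X)$.
\end{definition}

In each dimension the volumes of canonical weak Fano varieties are bounded \cite{Bir1}, and one wants to know the best bound. For threefolds it is $72$. Prokhorov proved this in the Gorenstein case \cite{Pr}. Lai posed the general problem and solved it for terminal threefolds of Picard rank two \cite{Lai}, with one case completed in \cite{LL}. Picard rank one was treated by Jiang, Liu and Liu \cite{JLL}, and the general case by Jiang, Zhang and Zou \cite{JZZ}. This leaves dimension four as the first open case.

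\begin{question}\label{Q}
What is the largest volume of a canonical weak Fano fourfold, and which fourfolds attain it?
\end{question}

Birkar gave an explicit but very large bound \cite{Bir2}. For $\epsilon$-lc varieties, the optimal order of growth in $\epsilon$ was found in \cite{BDY}. Sharp answers were known in two special classes.

\begin{theorem}
A canonical Fano fourfold has volume at most $3528$, with equality only for $\bP(1,1,12,28,42)$, provided that it is
\begin{enumerate}[$(i)$]
\item toric \cite{BKN}, or
\item Gorenstein, $\bQ$-factorial and of Picard rank one \cite{BY}.
\end{enumerate}
\end{theorem}

We answer Question \ref{Q} in general.

\begin{main}
Let $X$ be a weak Fano fourfold with canonical singularities. Then $(-K_X)^4\leq3528$. Equality holds if and only if the anticanonical model of $X$ is $\bP(1,1,12,28,42)$.
\end{main}

The first step follows Bie and Yu \cite{BY}. Their jet estimate, which builds on \cite{LZ}, shows that a large volume forces a pencil of very small degree. We adapt it to arbitrary Picard rank. Bie and Yu then use the integrality of intersection numbers on a member of the pencil. This is not available without the Gorenstein condition, and most of this paper is devoted to replacing it.

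We turn a member of the pencil into an affine threefold with one divisor at infinity, and study its regular functions of lowest degree. The lowest one defines a fibration by surfaces with essentially one adjoint section. By vanishing, this gives a Lipschitz estimate for log discrepancies. Minkowski's theorem then bounds the multiplicity of the divisor at infinity (Proposition \ref{key}). This use of Minkowski's theorem is modelled on the toric case, where it goes back to \cite{He}. Degrees are normalized so that $-K_X$ has degree one, and there are two cases:
\begin{enumerate}
\item[({\bf I})] there is a nonconstant function of degree below a threshold close to one;
\item[({\bf II})] there is no such function.
\end{enumerate}
The constant $3528$ arises in Case ({\bf I}). In Case ({\bf II}) we pass to a canonical Fano threefold of large index and find suitable functions there. The idea of using the gap theorem for minimal log discrepancies in this passage is Birkar's \cite{Bir2}.

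Section \ref{aux} contains results on surfaces and the multiplicity estimate. Section \ref{red} reduces the problem to threefolds and defines the two cases. They are treated in Sections \ref{I} and \ref{II}. Section \ref{opt} determines the fourfolds of maximal volume.

\section{Auxiliary results}\label{aux}
We use the minimal model program as in \cite{KM,BCHM}. A divisor and its birational push-forward are often denoted by the same letter. We need three known theorems on threefolds.

\begin{theorem}\label{known}
\begin{enumerate}[$(a)$]
\item A $\bQ$-Gorenstein threefold with minimal log discrepancy greater than $12/13$ is canonical \cite{J,LX}.
\item If $W$ is a canonical Fano threefold and $-K_W\sim_\bQ qB$ for a Weil divisor $B$, then $q\leq66$ \cite[Theorem 1.1]{JL}.
\item If $W$ is a $\bQ$-factorial canonical Fano threefold of Picard rank one, then $c_1(W)^3<4\hat c_2(W)\cdot c_1(W)$, where $\hat c_2$ is the orbifold Chern class \cite[Theorem 1.2]{JLL}.
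\end{enumerate}
\end{theorem}

We also use that nef and big divisors $D_1\leq D_2$ of equal volume coincide \cite[Theorem A]{FKL}.

\subsection{Data and their gaps}
\begin{definition}
A \emph{datum} $(Y,E,R,D)$ consists of a smooth projective variety $Y$, a reduced simple normal crossing divisor $E$, and $\bQ$-divisors $R\geq0$ and $D$ supported on $E$, such that $D$ is semiample and big and $K_Y\sim_\bQ R-D$. It is \emph{integral} if $R-D$ is integral and $K_Y\sim R-D$. Its \emph{gap} is
$$\gamma(Y)=1-\inf\{c\geq0 : K_Y+E+cD\text{ is pseudo-effective}\}.$$
\end{definition}

The gap is positive, because $R+E$ is big. A datum restricts to a datum on a general or generic fibre. We pull it back by pulling back $D$ and $K_Y-R$ and adding the exceptional divisors to the preimage of $E$. The gap is unchanged by log resolutions and by covers that are \'etale outside $E$. We pass to log resolutions without comment.

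Put $R_x=R-xD\sim_\bQ K_Y+(1-x)D$. By Kawamata--Viehweg vanishing,
\begin{equation}\label{van}
H^1(Y,\ru{R_x}+N)=0\qquad\text{for }x<1\text{ and }N\text{ nef and Cartier}.
\end{equation}
Prime divisors over $Y$ are identified with their valuations. For any $\bQ$-divisor $R$, let $A_R(\eta)$ be the log discrepancy of $\eta$ with respect to $(Y,-R)$.

Suppose $\dim Y\leq3$, $0\leq\Theta\leq E$, and the pseudo-effective threshold $c$ of $K_Y+\Theta+cD$ is positive. Represent multiples of $D$ by general divisors with small coefficients and run an MMP with scaling. It ends with a $\bQ$-factorial dlt Mori fibre space on which $K+\Theta+cD$ is relatively trivial. We call this \emph{the MMP for $\Theta$}.

\begin{lemma}\label{pos}
Let $h:Y\to B$ be a surjective morphism of smooth projective varieties and $\cF$ the foliation it defines. Let $E$ be a reduced simple normal crossing divisor and $D$ a semiample $\bQ$-divisor. If $K_Y+E+D$ is pseudo-effective on the general fibre, then $K_\cF+E^{\rm hor}+D$ is pseudo-effective. If $B=\bP^1$, one may replace $K_\cF$ by $K_Y+(H_1+H_2)_{\rm red}$ for any two distinct fibres $H_1,H_2$.
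\end{lemma}
\begin{proof}
The first assertion follows from \cite[Theorem 3.4]{CP}; see also \cite[Proposition 4.1]{Dr}. For $B=\bP^1$ we have $K_\cF\sim K_Y+H_1+H_2-\sum_H(H-H_{\rm red})$, the sum being over all fibres.
\end{proof}

\subsection{Surfaces}
\begin{lemma}\label{surf}
A datum of dimension one has gap at least $1/2$. Let $(S,E,R,D)$ be a datum of dimension two over $k=\bC$ or $\bC(z)$, with gap $\gamma<1/2$. Then there are an integer $n\geq1$ and numbers $\beta_1\geq\beta_2>0$ such that
$$\beta_1+\beta_2=1-\gamma,\qquad\beta_1\leq\tfrac12,\qquad\beta_2\leq\tfrac13,\qquad D^2\leq\frac1{n\beta_1\beta_2}.$$
In particular $\gamma\geq1/6$. Moreover:
\begin{enumerate}[$(a)$]
\item There is a nonconstant $y\in k(S)$ whose general fibre is a union of rational curves of total $D$-degree at most $1/\beta_1$.
\item If $n=1$ and $\beta_2\geq\gamma$, then $h^0(\ru{R+\sigma Q})=1$, where $Q$ is the polar divisor of $y$ and $\sigma=1-\gamma/\beta_2$.
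\item If $(\beta_1,\beta_2)=(\frac12,\frac13)$ and $D^2=6$, there are algebraically independent $y_1,y_2$ with $y_i\in H^0(\ru{R_x})$ for all $x<\gamma-\beta_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
For curves only $\bP^1$ matters, and there $\deg D\geq2$ and $E\neq0$.

For $S$, let $p:S\to S_0$ be the MMP for $E$. By the curve case, $S_0$ has Picard rank one over $k$. On $S_0$ we have
$$-(K+E)\equiv(1-\gamma)D,\qquad R+E\equiv\gamma D.$$
Each component of $E$ is smooth and ample, hence geometrically connected. If $E_1$ were one of several components, then $-(K+E)\cdot E_1\leq1\leq(R+E)\cdot E_1$, contradicting $\gamma<1/2$. So $E$ is irreducible. Write $D=TE$ and $A=\gamma T\geq1$.

Over $\bar k$, the curve $E$ is rational and passes through at most three singular points $P_i$, of types $\frac1{m_i}(1,q_i)$. Its strict transform on the minimal resolution is $K$-negative, so it has self-intersection $e\geq-1$, and $E^2=e+\sum q_i/m_i$. With three points we would get
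$$(1-\gamma)TE^2=-1+\sum1/m_i\leq E^2.$$
Then $(1-\gamma)T\leq1\leq\gamma T$, again a contradiction. So there are at most two points. Adding smooth points if necessary, we take exactly two, with $m_1\geq m_2\geq1$. Put
$$n=m_1m_2E^2,\qquad\beta_i=(1-\gamma)m_i/(m_1+m_2).$$
Since $(1-\gamma)TE^2=1/m_1+1/m_2$, we have $m_i=nT\beta_i$. The bound on $D^2$ follows from $D^2\leq(TE)^2$.

The toric valuations at $P_i$ correspond to the points $(a,l)$, with $a,l\geq0$, of the lattice $\bZ^2+\bZ\frac1{m_i}(1,q_i)$. Here $a$ is the log discrepancy for $(S_0,E)$ and $l$ is the multiplicity in $E$. Since $R\geq0$ and $D$ is nef on $S$, every nonzero such point satisfies $a+Al\geq1$. Now $n\equiv q_1m_2\bmod m_1$ and $n\equiv q_2m_1\bmod m_2$. So we may use $\frac1{m_1}(m_2,n)$ at $P_1$ and $\frac1{m_2}(m_1-m_2,n)$ at $P_2$. We obtain $\beta_2+\gamma\geq\beta_1$ and $\beta_1+\gamma\geq2\beta_2$, that is, $\beta_1\leq\frac12$ and $\beta_2\leq\frac13$.

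$(a)$ Let $N=E|_E$, and let $j\geq1$ be minimal with $\deg\rd{jN}\geq0$. Then $j\leq m_2$. As $H^1(S_0,(j-1)E)=0$, there is a function $y$ with polar divisor $jE$. For $0\leq i<j$ the quotient
$$\cO(K+(i+1)E)/\cO(K+iE)=\cO_E(K_E+\ru{iN})$$
has negative degree. Hence $h^0(K+jE)=0$. Since $S$ is geometrically rational, the general fibre of $y$ has only rational components. Its $D$-degree is at most $m_2TE^2=1/\beta_1$.

$(b)$ If $n=1$, writing out $\deg\rd{jN}\geq0$ expresses $j$ as a nonnegative integral combination of $m_1$ and $m_2$. So $j=m_2$. The divisor $\ru{R+\sigma Q}$ is effective and pushes forward to $(m_2-1)E$, whose only sections are the constants.

$(c)$ Here $n=1$, $(m_1,m_2)=(3,2)$, $T=6$ and $D=6p^*E$. Take $y_1,y_2$ with polar divisors $3E$ and $2E$. They are independent, since otherwise both would be polynomials in a function with polar divisor $E$. We have $\ddiv(y_i)\geq-\beta_iD$, and $A_{R_\gamma}\geq0$ because $(S_0,E)$ is dlt. This gives $(c)$.
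\end{proof}

\begin{lemma}\label{nine}
Let $S$ be a smooth projective surface and $R\sim_\bQ K_S+L$ with $L$ nef and big. Assume $L\cdot C\geq3/2$ for every smooth rational curve $C$ with $C^2=0$, and $h^0(\ru R)\leq1$. Then $L^2\leq9$. If $C$ is a general fibre of a genus one fibration, then also $L^2\leq\max\{4,2L\cdot C\}$.
\end{lemma}
\begin{proof}
We use the following form of vanishing. Let $Z$ be a smooth, possibly disconnected curve and $Z'\geq0$ an integral divisor. Suppose $L-Z-Z'$ is big, with Zariski decomposition $P+N$, and no component of $Z$ lies in $N$ or in the fractional part of $R$. Then $H^1(\ru{R-Z-Z'-N})=0$. So there is a line bundle on $Z$, of degree at least $\deg K_{Z_i}+P\cdot Z_i$ on each component $Z_i$, whose sections lift to sections of $\ru{R-Z'-N}\leq\ru R-Z'$.

Let $C$ be a general fibre of a fibration of positive genus. Taking two fibres for $Z$ shows that $L-2C$ is not big. Now let the genus be one. Let $f(s)$, for $0\leq s\leq\mu$, be the degree on $C$ of the positive part of $L-sC$, where $\mu\leq2$ is the pseudo-effective threshold. The function $f$ is concave, $f\leq L\cdot C$, and $L^2=2\int f$ \cite[Theorem 6.4]{LM}. This proves the last assertion if $\mu\leq1$. If $\mu>1$, taking $Z=C$ gives $f(1)\leq1$, and so
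$$\textstyle\int f\leq(2-\mu)L\cdot C+2(\mu-1)\leq\max\{2,L\cdot C\}.$$

Suppose that $L^2>9$, and take a very general point. If the Seshadri constant there is less than $3/2$, some curve $C$ of multiplicity $m$ has $L\cdot C<3m/2$. By \cite{EL} and the Hodge index theorem, $m(m-1)\leq C^2<m^2/4$. So $m=1$, $C^2=0$, and $C$ is a general fibre of a fibration. It has positive genus by assumption, and $L-2C$ is big because $L^2>4L\cdot C$. This is impossible.

So the Seshadri constant is at least $3/2$. Blow up the point, with exceptional curve $Z$, and let $g(s)$ be the degree on $Z$ of the positive part of $L-sZ$. Again $g$ is concave and $L^2=2\int g$. Also $g(s)\leq s$, with equality for $s\leq3/2$. Since $L^2>9$, the divisor $L-3Z$ is big. If $g(3)>1$, then $g(2)>1$, and lifting from $Z$ gives sections of $\ru R$ of multiplicities $0$ and $1$ at the point. Hence $g(3)\leq1$. By concavity, $g(s)\leq1-h(s-3)$ for some $h\geq1/3$. Therefore $L^2\leq(3h+1)^2/(h(h+1))\leq9$, a contradiction.
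\end{proof}

\subsection{Multiplicities of fibres}
For rational fibres, estimates like the next one appear in \cite{HJL} and, with a weaker constant, in \cite[Proposition 3.1]{BDY}, which follows an argument of Jiao.

\begin{lemma}\label{mult}
Let $\Sigma$ be a smooth surface, projective with connected fibres over a smooth curve germ. Let $R$ be a $\bQ$-divisor with effective horizontal part, such that $R-K_\Sigma$ is relatively nef of degree $t>0$. Let $\frac12<\epsilon\leq1$, and assume $A_R(\eta)\geq\epsilon$ for every divisor $\eta$ over the special fibre. Put $\theta=\epsilon^2/t$ if the fibres have genus zero. Put $\theta=\min\{\epsilon^2/t,(2\epsilon-1)/6\}$ if they have genus one and there is a section containing the horizontal part of $R$. Then $A_R(\eta)\geq\theta m(\eta)$, where $m(\eta)$ is the multiplicity of $\eta$ in the fibre.
\end{lemma}
\begin{proof}
Let $\Sigma_0$ be a relatively minimal model and $\Sigma_1$ its minimal blow-up with simple normal crossing fibre. The claim holds for components on $\Sigma_1$, whose multiplicities are $1$ in genus zero and at most $6$ in genus one. We argue by induction on the number of blow-ups needed to extract $\eta$. Write $A=A_R(\eta)$, $m=m(\eta)$ and $\mu=\theta m/\epsilon$. We may assume $\mu>1$.

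Suppose that, on some blow-up of $\Sigma_1$, the valuation $\eta$ is monomial with weights $(a,b)$ along transversal curves $F_1,F_2$, and that no other fibre component passes through its centre. On the weighted blow-up, $R-K$ has degree at most $t/m$ on the exceptional curve, whose self-intersection is $-1/ab$. Hence
\begin{equation}\label{wb}
A\geq aA_R(F_1)+bA_R(F_2)-tab/m.
\end{equation}
Blowing up the centre performs a step of Euclid's algorithm on $(a,b)$. If $\max\{a,b\}\geq\mu$, we therefore reach a stage where $\mu$ lies between $a$ and $b$. There $a+b\geq\mu+ab/\mu$, and \eqref{wb} gives $A\geq\epsilon\mu=\theta m$.

Assume first that some centre of $\eta$ on or above $\Sigma_1$ is a point lying on only one fibre component. Take the last such point, let $F_1$ be the component, and let $F_2$ be a general germ through the point. Then $\eta$ is monomial and $m=a\,m(F_1)$. If $\theta m(F_1)\leq\epsilon$, then $a\geq\mu$ and we are done. Otherwise $tab/m<\epsilon b$, and \eqref{wb} gives $A\geq aA_R(F_1)\geq\theta m$ by induction.

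It remains to treat $\eta$ monomial at a node $F_1\cap F_2$ of $\Sigma_1$, in genus one. For type $I_n$ we have $m\leq3\max\{a,b\}$, so the argument above applies. For the other types the fibre is a tree. Let $F_1$ be the component nearer to the section. Write $A_0$ for log discrepancy over $\Sigma_0$, and $\rho=(A_R-A_0)/m$. Since $K_{\Sigma_0}\equiv0$, intersecting $R-K$ with the part of the fibre beyond an edge shows that $\rho$ does not increase away from the section. So $\rho(\eta)\geq\rho(F_2)$. With $m_i=m(F_i)$ this gives
$$\frac Am\geq\frac\epsilon{m_2}-\max\Big\{0,\ \frac{A_0(F_2)}{m_2}-\frac{A_0(F_1)}{m_1}\Big\}.$$
If the maximum is zero, this is at least $\epsilon/6$. Otherwise, for the starred types $A_0(F_i)=1$ and $m_1\leq2m_2$, which gives $(2\epsilon-1)/m_1$. For types $II$, $III$, $IV$ we get at least $\frac\epsilon3-\frac16$, $\frac\epsilon2-\frac14$, $\epsilon-\frac13$. All these numbers are at least $(2\epsilon-1)/6$.
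\end{proof}

\begin{corollary}\label{mult3}
Let $(Y,E,R,D)$ be a datum of dimension three with $D\geq0$. Suppose $0\leq x<1$ and the coefficients of $R_x$ are at least $\epsilon-1$. Let $y,z$ be algebraically independent functions, $C$ the general fibre of $(y,z)$, and $t=D\cdot C$. Assume $C$ is a union of rational curves, or a curve of genus one meeting $E$ in one point. Define $\theta$ accordingly as in Lemma \ref{mult}. Then $A_{R_x}(\eta)\geq\theta e$ whenever $\eta$ restricts to $e$ times a divisorial valuation of $\bC(y,z)$.
\end{corollary}
\begin{proof}
Realize the valuation as a curve on a model of $\bC(y,z)$, and restrict to a general transversal curve. Apply Lemma \ref{mult} to $R_x+xD^{\rm hor}$. If $C$ has $N$ components, first pass to the Stein factorization. This divides $t$ by $N$ and $e$ by at most $N$.
\end{proof}

The following is our main tool.

\begin{proposition}\label{key}
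Let $z:Y\to\bP^1$ be a morphism with connected fibres from a smooth projective threefold, with generic fibre $S$. Let $R$ be a $\bQ$-divisor with simple normal crossing support, such that $\ru R\geq0$ and $R-K_Y$ is nef and big. Let $y:S\to\bP^1_{\bC(z)}$ be nonconstant, with polar divisor $Q$. Let $0\leq\sigma<1$ be rational and $0<\theta\leq1$. Assume that
\begin{enumerate}[$(i)$]
\item $h^0(S,\ru{R+\sigma Q})=1$;
\item $A_R(\eta)\geq\theta e$ whenever $\eta$ restricts to $e$ times a divisorial valuation of $\bC(y,z)$.
\end{enumerate}
Then every divisor $\xi$ over $Y$ satisfies
$$A_R(\xi)\geq\frac{\theta^2}{2-\sigma}\,\xi(1/z).$$
\end{proposition}
\begin{proof}
Put $s=1/z$. We may assume $\xi(s)>0$. The \emph{weight} of a divisor $\eta$ with $\eta(s)>0$ is $A_R(\eta)/\eta(s)$. It is unchanged when we extract roots of $s$. So we work over $\bK=\bigcup_N\bC(s^{1/N})$ and normalize valuations to be $1$ on $s$. Each $\eta$ then restricts to the valuation of $\bK(y)$ attached to a disc $\{\mathrm{ord}(y-c)\geq\rho\}$, with $c\in\bK$ and $\rho\in\bQ$. These discs form a metric tree, in which the distance between nested discs is the difference of their $\rho$'s. Let $\omega(v)$ be the infimum of the weights of divisors over the disc $v$.

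\emph{Claim.} We have $\omega(v)\leq\omega(v_1)+\dist(v,v_1)$. If $v$ lies between $v_1$ and $v_2$, then $\omega(v)\leq\max\{\omega(v_1),\omega(v_2)\}$.

To prove it, take divisors $\eta_i$ over $v_i\neq v$ and a rational $\mu<\omega(v)$. After a finite base change, choose a coordinate $u_0$ on the $y$-line in which $v$ is the unit disc. Work over the local ring at $s=0$, on a log resolution that contains the $\eta_i$ and on which $u_0$ is a morphism. Let $\lambda\in\bC$ be general, $u=1/(u_0-\lambda)$, and $\Gamma$ the polar divisor of $u$. Put $N=\ru{R-\mu\ddiv(s)}$.

A vertical component meeting $\Gamma$ lies over $v$, so $N\geq0$ near $\Gamma$. Since $H^1(N)=0$, there is a section $\varphi$ of $N+\Gamma$ such that $\varphi-u$ has no pole along $\Gamma$. On the generic fibre, $\varphi-u$ is a section of $\ru R$. By $(i)$, $\varphi=u+a$ with $a\in\bK$. Hence the weight of $\eta_i$ exceeds $\mu-v_i(u+a)$. In the coordinate $u$, the $v_i$ are subdiscs of the unit disc $v$. So $v_i(u+a)\leq\dist(v,v_i)$, and $v_i(u+a)$ cannot be positive for two discs in different residue classes. The claim follows.

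Let $\delta>0$ be the weight of $\xi$. The extensions of $\xi$ lie over a Galois orbit of discs. By the claim, the smallest disc $v_0$ containing them has $\omega(v_0)\leq\delta$. It is Galois invariant, so it contains the average of the conjugates of any of its centres. Translating $y$ by an element of $\bC(s)$, we may assume $v_0=\{\mathrm{ord}\,y\geq\rho_0\}$. Write $\omega(\rho)$ for the value of $\omega$ at $\{\mathrm{ord}\,y\geq\rho\}$.

Let $H$ be the polar divisor of $y/s^{\rho_0}$, which is nef on a suitable resolution. By $(i)$, the claim also holds for $R+\sigma H$. This replaces $\omega(\rho)$ by $\omega(\rho)+\sigma\max\{0,\rho_0-\rho\}$. Therefore
$$\omega(\rho)\leq\delta+\max\{\rho-\rho_0,\ (1-\sigma)(\rho_0-\rho)\}.$$
On the other hand, $(ii)$ gives $\omega(p/m)\geq\theta/m$ for all integers $p$ and $m\geq1$. So at every such $(m,p)$, one of the linear forms
$$m\delta+(p-m\rho_0),\qquad m\delta-(1-\sigma)(p-m\rho_0)$$
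is at least $\theta$. Their determinant has absolute value $(2-\sigma)\delta$. If this were less than $\theta^2$, Minkowski's theorem would give a nonzero integer point where both forms have absolute value less than $\theta$. As $\theta\leq1$, this point has $m\neq0$, and we may take $m>0$. This is a contradiction.
\end{proof}

\section{Reduction to threefolds}\label{red}
\subsection{Construction}
Let $X_0$ be a canonical weak Fano fourfold. A small $\bQ$-factorialization of $X_0$ is a Mori dream space. Choose a $\bQ$-factorial birational contraction $X$ of it with least Picard rank. Then every effective divisor on $X$ is movable, and after a small modification $L=-K_X$ is nef and big.

A general $\Delta\sim_\bQ-K_{X_0}$ defines a canonical pair, which is crepant to its image on $X$. So $X$ is canonical. On a common resolution, the pull-back of $-K_{X_0}$ is at most that of $L$. If the volumes agree, so do the pull-backs and the anticanonical models. Hence it suffices to prove the Main Theorem for $X$.

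Each facet of the effective cone gives a small modification $X_i$ with a Mori fibre structure $X_i\to Z_i$. Let $\cT_i\subset T_X$ be the corresponding foliation. Let $\Gamma_i$ be the class of a general complete intersection curve in a general fibre, scaled so that $L\cdot\Gamma_i=1$. These curves avoid any given subset of codimension two, so we may regard them as curves on a resolution $\pi:\tilde X\to X$.

No $\cT_i$ contains another. The $\Gamma_i$ span $N_1(X)$, so the fields $\bC(Z_i)$ intersect in $\bC$. Let $\cT_1$ have the largest rank, say $d$. Each $\bC(Z_i)$ is algebraically closed in $\bC(X)$, so we can choose indices $1,\dots,k$ with $k\leq5-d$ whose fields already intersect in $\bC$. Degrees and slopes are taken with respect to $\Gamma=\frac1k\sum_{i\leq k}\Gamma_i$, as in \cite{GKP}.

\begin{lemma}\label{tail}
An algebraically integrable foliation $\cF$ of rank one or two has degree at most $1/2$ or $5/6$, respectively. In rank three its degree is at most $11/12$ if $\rho(X)\geq2$. If $\rho(X)=1$, it is at most $1-\gamma$, where $\gamma$ is the gap of the datum induced on a general leaf.
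\end{lemma}
\begin{proof}
Along $\Gamma_i$ the sheaf $T_X/\cT_i$ is trivial. So $\delta_i=c_1(\cF)\cdot\Gamma_i$ is at most $c_1(\cF\cap\cT_i)\cdot\Gamma_i$. In particular $\delta_i\leq1$ if $\cT_i\subset\cF$.

Suppose $0\neq\cF\cap\cT_i\neq\cT_i$. Resolve this foliation to a fibration of $\tilde X$ with general fibre $G$. Let $E$ and $R$ be the restrictions to $G$ of the reduced exceptional divisor and of $K_{\tilde X/X}$. An ample divisor on the space of leaves gives a relatively ample divisor on $X_i$, because $\rho(X_i/Z_i)=1$. Hence $\pi^*L|_G$ is $\bQ$-linearly equivalent to a divisor $D$ supported on $E$, and $(G,E,R,D)$ is a datum. Lemma \ref{pos} gives $\delta_i\leq1-\gamma(G)$. By Lemma \ref{surf}, if $\cT_i\not\subset\cF$, then $\delta_i\leq0$, $\frac12$ or $\frac56$ when $\cF\cap\cT_i$ has rank $0$, $1$ or $2$. This settles the case $\rho(X)=1$.

Let $\rho(X)\geq2$, so that $k\geq2$. Some $\cT_i$ with $i\leq k$ is not contained in $\cF$. In rank one, all $\delta_i\leq\frac12$ unless $\cF=\cT_j$, in which case $\delta_i\leq0$ for $i\neq j$. In higher rank, the degree is at most $3/4$, $5/6$ or $11/12$ for $d=1,2,3$. Finally let $d=3$ and let $\cF$ have rank two. If $\cF\subset\cT_1$, then $\delta_1,\delta_2\leq\frac56$. Otherwise $\delta_1\leq\frac12$. In both cases the degree is at most $5/6$.
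\end{proof}

The next lemma is \cite[Theorem 3.2]{BY} for a movable class. The threshold $1/32$ used after it also appears there.

\begin{lemma}\label{jet}
The Harder--Narasimhan slopes $\mu_1\geq\dots\geq\mu_4$ of $T_{\tilde X}$, counted with multiplicity, are positive, and $L^4\leq(5/4)^4/(\mu_1\mu_2\mu_3\mu_4)$.
\end{lemma}
\begin{proof}
Every step of the filtration with positive slopes is an algebraically integrable foliation \cite[Theorem 1.1]{CP}. We have $\sum\mu_i=1$, and proper such foliations have degree less than one. So all $\mu_i>0$.

Filter the trivial bundle $H^0(mL)\otimes\cO$, of rank $N$, by the kernels of the jet maps. The $j$-th graded piece embeds in $\mathrm{Sym}^j\Omega\otimes\cO(m\pi^*L)$, whose slopes are $m-a\cdot\mu$ for $a\in\bZ_{\geq0}^4$ with $|a|=j$. The degrees of the pieces add up to zero. So there are $N$ distinct vectors $a$ for which the average of $a\cdot\mu$ is at most $m$. The least possible average is asymptotic to $\frac45(24N\prod\mu_i)^{1/4}$. Now let $m\to\infty$ through divisible values.
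\end{proof}

From now on we assume $L^4\geq3528$. If the slopes were majorized by $(\frac12,\frac13,\frac{13}{96},\frac1{32})$, Lemma \ref{jet} would give $L^4\leq45000/13<3528$. So by Lemma \ref{tail}, $\rho(X)=1$, the filtration has a step of rank three, and $\mu_4<1/32$.

This step defines a pencil on $X$ with irreducible general members $G_0,G_1\equiv L/w$. The normal class of the foliation is at most $2G_0$, so $\mu_4\leq2/w$. Let $G\subset\tilde X$ be the strict transform of $G_0$. Its datum has $D=w\pi^*G_1|_G$, and its volume $V_0=D^3$ and gap $\gamma$ satisfy
\begin{equation}\label{leaf}
L^4=wV_0,\qquad\gamma\leq2/w,\qquad\gamma<1/32.
\end{equation}

\begin{lemma}\label{irr}
Let $(Y,E,R,D)$ be a datum of dimension three. Let $Y\dashrightarrow W$ be a birational contraction to a $\bQ$-factorial klt Mori fibre space. Assume $-(K_W+E+cD)$ is relatively ample for some $c>5/6$. Then the base is a point, and $E$ is irreducible on $W$.
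\end{lemma}
\begin{proof}
Make $Y\to W$ a morphism and add its exceptional divisors to $E$. If the base had positive dimension, the general fibre would have gap less than $1/6$, contrary to Lemma \ref{surf}. If $E$ had two components on $W$, some nonconstant function would have all its zeros and poles in $E$. Its fibres have gap at least $1/6$. Then $K_Y+E+\frac56D$ is pseudo-effective by Lemma \ref{pos}, a contradiction.
\end{proof}

\begin{definition}
A \emph{model} is an integral datum $(Y,E,R,D)$ with a birational morphism $p:Y\to W$ to a $\bQ$-factorial klt Fano threefold of Picard rank one, such that $E$ consists of the exceptional divisors and one prime divisor $\xi\subset W$, and $D=Tp^*\xi$. We put
$$\alpha=A_R(\xi)/T,\qquad V=D^3,\qquad U=W\setminus\xi.$$
\end{definition}
Thus $K_W+\xi\equiv-(1-\alpha)D$.

We construct a model from $G$. Take a cyclic cover, \'etale outside $E$, on which the datum is integral, and run the MMP for $E$. By Lemma \ref{irr} it ends with a Fano threefold $W$ on which $E$ is a prime divisor $\xi$. On a common resolution, replace $D$ by $p^*p_*D\geq D$ and increase $R$ by the same divisor. This gives a model with $(W,\xi)$ dlt and
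\begin{equation}\label{model}
\alpha=\gamma,\qquad V\geq V_0.
\end{equation}

\subsection{Notation}
Consider any model with $\alpha\leq1/15$. For $f\in\cO(U)$ put $\deg f=-\xi(f)/T$. Choose a nonconstant $z\in\cO(U)$ of least degree, and $y\in\cO(U)\setminus\bC[z]$ of least degree. Let $S$ be a general fibre of $z$ on $Y$, and $C$ a general fibre of $(y,z)$. Put
$$\beta=\deg z,\quad\kappa=\deg y,\quad b=\alpha+\beta,\quad\nu=D^2\cdot S=\beta V,\quad t=D\cdot C\leq\kappa\nu.$$

\begin{lemma}\label{low}
\begin{enumerate}[$(a)$]
\item $S$ is connected and $\gamma(S)\leq b$. Hence $\beta\geq\frac16-\alpha>\alpha$.
\item We have $(1-\alpha)^2\nu\leq9$. If $\kappa\geq b$, then $h^0(S,\ru R)=1$, $\nu\leq9$ and $t\leq3\sqrt\nu-(1-b)\nu$.
\item Let $b<1$. Then $C$ is a union of rational curves, or a curve of genus one meeting $E$ in one point. In the second case $(1-b)t\leq1$ and $b+\kappa\geq1$.
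\end{enumerate}
\end{lemma}
\begin{proof}
$(a)$ The Stein factorization of $z$ is a rational curve, and it has one point over $\infty$ because $\xi$ is prime. So $z$ is a polynomial in a function of $\cO(U)$ with connected fibres. By minimality $S$ is connected. It follows that elements of $\cO(U)$ that are constant on general fibres lie in $\bC[z]$. If $K_S+E+cD$ is pseudo-effective, then so is $K_W+\xi+(\beta+c)D$ by Lemma \ref{pos}. Thus $c\geq1-b$.

$(b)$ Let $x<1$. By \eqref{van}, a section of $\ru{R_x}$ on $S=\{z=z_0\}$ lifts to a section of $\ru{R_x}+S$. Multiplying by $z-z_0$, we find that
\begin{equation}\label{lift}
\text{sections of $\ru{R_x}|_S$ extend to elements of $\cO(U)$ of degree $<b-x$.}
\end{equation}
In two such steps, sections on $C$ extend to elements of degree less than $b+\kappa-x$.

For $x=\alpha$, \eqref{lift} gives $h^0(S,\ru{R_\alpha})\leq1$. Rational curves of square zero on $S$ have $D$-degree at least two, so Lemma \ref{nine} gives $(1-\alpha)^2\nu\leq9$. If $\kappa\geq b$, the same argument applies with $x=0$. Moreover, for $1-x>3/\sqrt\nu$, Lemma \ref{nine} gives a nonconstant section on $S$. Hence $\kappa\leq b-1+3/\sqrt\nu$, which bounds $t$.

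$(c)$ For $x=b$, the sections on $C$ extend to polynomials in $z$. By integrality, this says that $h^0(C,K_C+\ru{(1-b)D})\leq1$. The components of $C$ have the same genus. If it is positive, then $C$ is connected of genus one and $\ru{(1-b)D}$ has degree one on $C$. Components of $E$ centred in $U$ do not meet $C$, and the others lie in $D$. So $C$ meets $E$ once and $(1-b)t\leq1$. Finally, $\ru{R_x}|_C$ has a nonzero section for every $x<1$, so $b+\kappa\geq1$.
\end{proof}

For the model \eqref{model} we distinguish Case ({\bf I}), where $b<1$, and Case ({\bf II}), where $b\geq1$.

\section{Proof of Main Theorem: Case ${\bf(I)}$}\label{I}
\begin{proposition}\label{caseI}
A model with $\alpha\leq1/32$ and $b<1$ satisfies $V\leq1764\alpha$. If equality holds, then $\alpha=1/42$, $\beta=1/7$, $\nu=6$, and the generic fibre of $z$ has $(\beta_1,\beta_2)=(\frac12,\frac13)$.
\end{proposition}
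\begin{proof}
We estimate $V/\alpha=\nu/(\alpha\beta)$. By Lemma \ref{low}, $\nu<9.6$ and $\beta\geq13/96$. Corollary \ref{mult3} applies to $(y,z)$ with $x=0$ and $\epsilon=1$. Its constant is $\theta=1/t$, or else $\theta=1/6$ and $C$ has genus one.

\emph{Step 1: $\kappa<b$.} We claim that some divisor $\eta$ is trivial on $\bC(y/z)$ and satisfies
\begin{equation}\label{res}
A_R(\eta)\leq\mu\,\eta(1/z),\qquad\mu=2\alpha/\beta<1.
\end{equation}
If $\kappa=\beta$, then every $y-cz$ has degree $\beta$, and we take $\eta=\xi$.

Let $\kappa>\beta$ and suppose there is no such $\eta$. Let $\Sigma=\{y/z=c\}$ be a general fibre, and put $N=\ru{R+\mu\ddiv(z)}$. Then $N\geq0$ near $\Sigma$, and $H^1(N)=0$. So $N+\Sigma$ has a section $\psi$ with the same polar part along $\Sigma$ as $u=z/(y-cz)$. The function $h=z(u-\psi)$ is regular on $U$. Now $\xi(\psi)>\alpha T$, while $\xi(u)=(\kappa-\beta)T<\alpha T$. Hence $\deg h=2\beta-\kappa$, which lies strictly between $0$ and $\beta$. This contradicts the choice of $z$ and proves the claim.

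The restriction of $\eta$ to $\bC(y/z)(z)$ is $\eta(1/z)$ times the valuation at $z=\infty$. So \eqref{res} and Corollary \ref{mult3} give $\theta\leq2\alpha/\beta$, and $V/\alpha\leq2\nu/(\theta\beta^2)$. If $\theta=1/t$, this is at most $2\nu^2b/\beta^2<1676$. If $\theta=1/6$, then $2b>b+\kappa\geq1$, so $\beta\geq15/32$ and $V/\alpha<525$.

In the remaining steps $\kappa\geq b$. Thus $h^0(S,\ru R)=1$ and $\nu\leq9$.

\emph{Step 2: $\gamma(S)\geq1/2$.} Here $b\geq1/2$, so $\beta\geq15/32$ and $b/\beta\leq16/15$. Proposition \ref{key} with $\sigma=0$ gives $\alpha/\beta\geq\theta^2/2$. Hence $V/\alpha\leq2\nu/(\theta\beta)^2$.

Lemma \ref{low}$(b)$ gives $t\leq9b$. So if $\theta=1/t$, then $V/\alpha\leq1458(16/15)^2<1659$. If $\theta=1/6$, Lemmas \ref{nine} and \ref{low}$(c)$ give $\nu\leq\min\{9,2/(1-b)\}$. On the ranges $[0.5,0.6]$, $[0.6,0.7]$ and $[0.7,1)$ for $b$, the quantity $72\nu/\beta^2$ is then less than $1639$, $1484$ and $1449$.

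\emph{Step 3: $g=\gamma(S)<1/2$.} Apply Lemma \ref{surf} to the generic fibre of $z$, and use the function from that lemma in place of $y$. By Corollary \ref{mult3} we may take $\theta=\beta_1$. Proposition \ref{key} gives $\alpha\geq\beta/m$ with $m=2/\beta_1^2$. If $n=1$ and $g\leq1/4$, then $\beta_2\geq\frac12-g\geq g$. In that case Lemma \ref{surf}$(b)$ allows the smaller value $m=(1-\beta_1)/(\beta_1^2\beta_2)$.

Since $\alpha+\beta\geq g$, we have $g/(m+1)\leq\alpha<g/2$. Therefore
$$\alpha\beta\geq\alpha(g-\alpha)\geq g^2m/(m+1)^2.$$
As $m\geq6$, we obtain
\begin{equation}\label{F}
\frac V\alpha\leq\frac{(m+13/6)\,\nu}{g^2}\leq\frac{m+13/6}{n\beta_1\beta_2g^2}.
\end{equation}
For both values of $m$, the right side is a log-convex function of $(\beta_1,\beta_2)$. So it suffices to evaluate it at the vertices of the relevant polygons. The values below are rounded up, and the first is exact.
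$$\begin{array}{l|l|l}
\text{range}&\text{vertices }(\beta_1,\beta_2)&\text{values}\\\hline
g\leq\frac14,\ n=1&(\frac12,\frac13),(\frac12,\frac14),(\frac5{12},\frac13)&1764,\ 1302,\ 1411\\[2pt]
g\leq\frac14,\ n\geq2&(\frac12,\frac13),(\frac12,\frac14),(\frac5{12},\frac13)&1098,\ 651,\ 789\\[2pt]
\frac14\leq g\leq\frac13&(\frac12,\frac14),(\frac5{12},\frac13),(\frac13,\frac13),(\frac12,\frac16)&1302,\ 1577,\ 1634,\ 1098
\end{array}$$
For $\frac13\leq g<\frac12$, use $\nu\leq9$ and $m\leq8/(1-g)^2$ in the middle term of \eqref{F}. The resulting bound is log-convex in $g$, with values $1633.5$ and $1230$ at the endpoints.

So $V\leq1764\alpha$. Equality is possible only at the first vertex, where $m=6$. It forces $\nu=6$, $\alpha=g/7$ and $\beta=g-\alpha$.
\end{proof}

In Case ({\bf I}), \eqref{leaf} and \eqref{model} now give
\begin{equation}\label{chain}
L^4=wV_0\leq2V/\alpha\leq3528.
\end{equation}

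\section{Proof of Main Theorem: Case ${\bf(II)}$}\label{II}
\begin{lemma}\label{gap}
Let $(Y,E,R,D)$ be a datum of dimension three, with $R=\sum r_iE_i$. For a rational $0<\tau<1/13$ put $\Theta=\sum\max\{\tau-r_i,0\}E_i$. Suppose the pseudo-effective threshold $c$ of $K_Y+\Theta+cD$ is at least $1-\lambda$, where $0<\lambda<1$. Then the MMP for $\Theta$ ends with a canonical Mori fibre space $W'$, on which $E$ is relatively ample and
$$D-(\tau/\lambda)E\qquad\text{and}\qquad-K_{W'}-\tau(1/\lambda-1)E$$
are relatively nef.
\end{lemma}
\begin{proof}
The initial pair has log discrepancies at least $1-\tau>12/13$, and the MMP does not decrease them. So $W'$ is canonical by Theorem \ref{known}$(a)$. The divisor $E$ is big, hence relatively ample. Over the base we have $(1-c)D\equiv R+\Theta\geq\tau E$ and $-K_{W'}\equiv\Theta+cD$. This gives the last assertion.
\end{proof}

\begin{corollary}\label{w}
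In \eqref{leaf} we have $w\leq859$.
\end{corollary}
\begin{proof}
Let $E_i$ be a component of $E\subset G$ that survives on the normalization of $G_0$. Let $d_i\geq0$ be its coefficient in the different of $(X,G_0)$, and $z_i>0$ its coefficient in $\pi^*G_1|_G$. Adjunction gives $r_i=z_i-d_i$. If $d_i<1/2$, then $d_i=0$ and $X$ is smooth at the generic point of the image of $E_i$ \cite[Proposition 16.6]{Ko}. In that case $r_i\geq1$.

So the push-forward of $\Theta$ is at most the different. If $K_G+\Theta+cD$ is pseudo-effective, it follows that $(K_X+G_0+cL)\cdot L^2\cdot G_0\geq0$. Thus Lemma \ref{gap} applies with $\lambda=1/w$. A general fibre of $W'$ is a canonical Fano variety with $-K\equiv qE$ and $q\geq\tau(w-1)$. In dimension three $q\leq66$ by Theorem \ref{known}$(b)$. In lower dimension the fibre is Gorenstein of degree at most $9$, so $q\leq9$. Now let $\tau\to1/13$.
\end{proof}

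The next lemma produces functions on canonical Fano threefolds of large index.

\begin{lemma}\label{RR}
Let $W'$ be a $\bQ$-factorial canonical Fano threefold of Picard rank one, with $-K_{W'}\sim qB$ for a prime divisor $B$. Put $V'=(-K_{W'})^3$ and $u=V'/q^2$. If $3\leq N\leq q$ and $h^0(jB)=1$ for $0\leq j<N$, then
$$\frac{u(N^2-1)}{12}+\frac{u^2N(N^2-1)(N^2-4)}{720}+\frac{V'}{48}\leq1+\frac1N.$$
\end{lemma}
\begin{proof}
Put $P(j)=\chi(jB)-\chi(jB+K_{W'})$. We first show that
$$\phi(j)=P(j)-uj^2/2-V'/48$$
is a nonnegative combination of characters $j\mapsto\zeta^j$, with $\zeta$ a root of unity.

The variety $\mathrm{Spec}_{W'}\bigoplus_{j\in\bZ}\cO(jB)$ is Gorenstein and canonical. Take an equivariant terminalization, and let $\cW$ be its quotient stack by $\mathbb G_m$. Then $\cW$ has isolated hypersurface singularities and cyclic stabilizers, and $B$ defines a line bundle on $\cW$ with the same Euler characteristics. As $W'$ is canonical and $\cW\to W'$ is crepant, $\cW$ has no stabilizers in codimension one and its coarse space is canonical. By Riemann--Roch \cite{To,BFQ}, $P(j)$ is a sum over the components of the inertia stack.

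The identity component contributes $uj^2/2+c_1\cdot c_2(\cW)/12$. Over a general surface in $W'$, we have only resolved Du Val points of local covers, which increases the orbifold Euler number. Hence $c_1\cdot c_2(\cW)\geq c_1\cdot\hat c_2(W')>V'/4$, by Theorem \ref{known}$(c)$.

On a one-dimensional component, the automorphism has normal eigenvalues $\varepsilon^{\pm1}$ and acts trivially on $K$. The contribution is therefore $\zeta^j$ times a sum of terms $\deg(-K)/|1-\varepsilon|^2\geq0$.

Consider an isolated fixed point of an automorphism $g$ on $\{f=0\}\subset\bC^4$. Let $e^{2\pi ia_1},\dots,e^{2\pi ia_4}$ and $e^{2\pi ia_0}$ be the eigenvalues on the coordinates and on $f$, with $0\leq a_l<1$. Put $a=a_1+\dots+a_4-a_0$. The contribution is a positive multiple of $\zeta^j(1-e^{2\pi ia})$ times the value at $g$ of the equivariant Hilbert series. Up to a positive factor, it equals $\zeta^j$ times
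$$-\frac{\sin\pi a\,\sin\pi a_0}{\prod_{l=1}^4\sin\pi a_l}\qquad\text{or}\qquad-\frac{\sin\pi a}{\prod_{l=1}^3\sin\pi a_l}.$$
The first formula applies when $a_1,\dots,a_4\neq0$, and it vanishes if $a_0=0$. Otherwise exactly one of them vanishes, say $a_4$, and $a_0=0$; then the second applies. This includes smooth points. In the nonvanishing cases, Reid's criterion for canonical hyperquotients \cite[(4.6)]{Re}, applied to $g$ and $g^{-1}$, gives $1\leq a\leq2$. So the coefficient is nonnegative, and the assertion on $\phi$ is proved.

By duality and vanishing, $P(0)=2$ and $P(j)=1$ for $0<|j|<N$. Hence the $N\times N$ matrix
$$\phi(i-j)=\delta_{ij}+1-V'/48-u(i-j)^2/2$$
is positive semidefinite. Put $x_i=i-(N+1)/2$. The mean of the $x_i^2$ is $s=(N^2-1)/12$, and $d^2=\sum(x_i^2-s)^2=N(N^2-1)(N^2-4)/180$. On the orthonormal vectors $(1,\dots,1)/\sqrt N$ and $(x_i^2-s)_i/d$, the form has matrix
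$$\begin{pmatrix}1+N(1-V'/48-us)&-ud\sqrt N/2\\-ud\sqrt N/2&1\end{pmatrix}.$$
The lemma says that its determinant is nonnegative.
\end{proof}

\begin{proposition}\label{caseII}
A model with $\alpha\leq1/32$, $b\geq1$ and $V\geq4.1$ satisfies $V<1764\alpha$.
\end{proposition}
\begin{proof}
Suppose $\alpha\leq V/1764$. Lemma \ref{low}$(b)$ gives $V=\nu/\beta\leq9/(1-\alpha)^3$. Using these two inequalities twice, we get $V<9.16$ and
\begin{equation}\label{192}
\alpha<1/192.
\end{equation}

\emph{Step 1: a canonical model.} Pushing forward to $W$ shows that Lemma \ref{gap} applies with $\lambda=\alpha$. Take $\tau$ close to $1/13$. Then $D-14E$ is relatively nef on $W'$, so $-(K_{W'}+E+0.9D)$ is relatively ample. By Lemma \ref{irr}, $W'$ has Picard rank one and $E$ is a prime divisor $B$ on it. By integrality, $R-D$ pushes forward to $-qB\sim K_{W'}$ for an integer $q\geq\tau(1/\alpha-1)$. For $\tau$ close enough to $1/13$, this gives
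$$1/\alpha\leq13q+1,\qquad q\geq15.$$

On a common resolution, let $D'$ be the pull-back of $qB$ and $R'=R-D+D'$. Then $R'=K_{Y/W'}\geq0$, and we have a second model with $\alpha'=1/q$. We mark its invariants with primes.

Put $x=1-c\leq\alpha$. Since $cD\leq D'$ by negativity, we have $R_x\leq R'$. The divisor $R_x$ pushes forward to $-\Theta$ on $W'$. So $A_{R_x}$ is at least the log discrepancy of the final pair of the MMP, and $A_{R_x}>12/13$. Also $V'\geq(1-\alpha)^3V$. Together with $V\geq4.1$ and $V\geq1764\alpha$, this yields
\begin{equation}\label{V'}
V'\geq\max\{4.07,\ 132/q\}.
\end{equation}

Every prime divisor of $U$ is the zero set of a regular function on $U$. If it were exceptional over $W'$, that function would have divisor supported on $B$, which is impossible. Hence $\cO(U')\subset\cO(U)$, and in particular
\begin{equation}\label{pole}
\xi(1/z')\geq\beta T\geq(1-\alpha)T.
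\end{equation}

\emph{Step 2: $b'<1$.} Write $\beta'=k/q$, so that $b'=(k+1)/q$. If $b'\geq1$, Lemma \ref{RR} applies with $N=q-1$ and gives
$$\frac{V'(1-2/q)}{12}+\frac{V'^2(q-5)}{720}+\frac{V'}{48}\leq1+\frac1{q-1}.$$
By \eqref{V'}, the left side exceeds $1.047$ for $q\geq33$. For $15\leq q\leq32$ it is at least $(37.95-143/q)/q>1+1.4/q$. Both are contradictions.

\emph{Step 3: $\kappa'\geq b'$.} Otherwise $\kappa'=\beta'$, since degrees lie in $\frac1q\bZ$. Then $B$ is trivial on $\bC(y'/z')$, with $A_{R'}(B)=1$ and $B(1/z')=k$. We have
$$t'\leq\beta'\nu'\leq9(15/14)^2k/q<k.$$
So Corollary \ref{mult3} forces $C'$ to have genus one and $k\leq6$. Then $b'+\kappa'\leq13/15$, contradicting Lemma \ref{low}$(c)$.

\emph{Step 4: $t'\leq8.1$.} If $b'\leq0.9$, this follows from Lemma \ref{low}$(b)$. If $b'>0.9$, then $k\geq13$ and $\beta'>5/6$. Lemma \ref{RR} with $N=k$ gives $V'\beta'^2=uk^2<6$. Hence $\nu'<7.2$ and $t'\leq3\sqrt{7.2}<8.1$.

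\emph{Step 5.} We have $0\leq\ru{R_x}\leq\ru{R'}$, so $h^0(S',\ru{R_x})=1$ by Step 3 and Lemma \ref{low}$(b)$. Also $D\cdot C'\leq t'/c<8.15$. By Step 2, Corollary \ref{mult3} applies to $R_x$ and $(y',z')$ with $\epsilon=12/13$. Its constant satisfies $\theta\geq(12/13)^2/8.15$, so $\theta^2/2>1/183$. Proposition \ref{key} and \eqref{pole} give
$$\alpha T\geq A_{R_x}(\xi)\geq(1-\alpha)T/183.$$
Thus $\alpha\geq1/184$, contradicting \eqref{192}.
\end{proof}

In Case ({\bf II}), if $V\geq4.1$ then $L^4\leq2V/\alpha<3528$. If $V<4.1$, Corollary \ref{w} gives $L^4<859\cdot4.1<3528$. So Case ({\bf II}) does not occur when $L^4\geq3528$. With \eqref{chain}, this proves the inequality in the Main Theorem.

\section{The optimal example}\label{opt}
The space $\bP=\bP(1,1,12,28,42)$ is toric and Gorenstein, hence canonical. Its volume is $84^4/(12\cdot28\cdot42)=3528$. The following completes the proof of the Main Theorem.

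\begin{proposition}
If the fourfold $X$ of Section \ref{red} has $L^4=3528$, then $X\cong\bP$.
\end{proposition}
\begin{proof}
We are in Case ({\bf I}), with equality throughout \eqref{chain}. So $\alpha=1/42$, $w=84$ and $V_0=V=42$. Since the volume did not grow, the cyclic cover was trivial and $D$ was not enlarged. Thus the model has the same divisors $R$ and $D$ as $G$, up to pull-back.

The function $z$ has degree $1/7$, and $b=1/6$. Take the functions $y_1,y_2$ of Lemma \ref{surf}$(c)$ on a general fibre $S$. By \eqref{lift} they extend to elements of $\cO(U)$ of degrees at most $1/2$ and $1/3$. We obtain algebraically independent functions $f_d$ of degree at most $d$, for $d=\frac17,\frac13,\frac12$. As $(W,\xi)$ is dlt, $A_{R_\alpha}\geq0$. Hence $f_d\in H^0(G,\ru{R_x})$ for every $x<\frac1{42}-d$.

On $\tilde X$ put $N=\ru{K_{\tilde X/X}-84x\,\pi^*G_1}$. Then $N|_G=\ru{R_x}$ and $H^1(N)=0$. So $f_d$ lifts to a section of $N+G$. For $x$ just below $\frac1{42}-d$, this divisor pushes forward to $(84d-1)G_1+G_0\sim84d\,G_0$. Together with the two sections defining the pencil, we get algebraically independent sections of $\cO_X(jG_0)$ for $j=1,1,12,28,42$.

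They define a dominant rational map $X\dashrightarrow\bP$. On a resolution, the pull-back of $\cO_\bP(84)$ is at most that of $84G_0$. Both $\cO_\bP(84)$ and $84G_0$ have volume $3528$. So the map is birational and the two pull-backs coincide. Since both divisors are ample, the map is an isomorphism.
\end{proof}

\begin{thebibliography}{BCHM}
\bibitem[BKN]{BKN} G. Balletti, A. Kasprzyk, B. Nill, \emph{On the maximum dual volume of a canonical Fano polytope}, Forum Math. Sigma 10 (2022).
\bibitem[BFQ]{BFQ} P. Baum, W. Fulton, G. Quart, \emph{Lefschetz--Riemann--Roch for singular varieties}, Acta Math. 143 (1979).
\bibitem[BDY]{BDY} P. Bie, P. Du, Z. Yu, \emph{Sharp polynomial upper bounds for anticanonical volumes}, arXiv:2610.10537.
\bibitem[BY]{BY} P. Bie, Z. Yu, \emph{Sharp anticanonical volume bounds for Gorenstein Fano fourfolds of Picard number one}, arXiv:2610.09419.
\bibitem[Bi1]{Bir1} C. Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. 193 (2021).
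\bibitem[Bi2]{Bir2} C. Birkar, \emph{Anticanonical volume of Fano 4-folds}, arXiv:2205.05288.
\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
\bibitem[CP]{CP} F. Campana, M. P\u aun, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES 129 (2019).
\bibitem[Dr]{Dr} S. Druel, \emph{On foliations with nef anti-canonical bundle}, arXiv:1507.01348.
\bibitem[EL]{EL} L. Ein, R. Lazarsfeld, \emph{Seshadri constants on smooth surfaces}, Ast\'erisque 218 (1993).
\bibitem[FKL]{FKL} M. Fulger, J. Koll\'ar, B. Lehmann, \emph{Volume and Hilbert function of $\mathbb R$-divisors}, Michigan Math. J. 65 (2016).
\bibitem[GKP]{GKP} D. Greb, S. Kebekus, T. Peternell, \emph{Movable curves and semistable sheaves}, Int. Math. Res. Not. (2016).
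\bibitem[HJL]{HJL} J. Han, C. Jiang, Y. Luo, \emph{Shokurov's conjecture on conic bundles with canonical singularities}, Forum Math. Sigma 10 (2022).
\bibitem[He]{He} D. Hensley, \emph{Lattice vertex polytopes with interior lattice points}, Pacific J. Math. 105 (1983).
\bibitem[J]{J} C. Jiang, \emph{A gap theorem for minimal log discrepancies of non-canonical singularities in dimension three}, arXiv:1904.09642.
\bibitem[JL]{JL} C. Jiang, H. Liu, \emph{A canonical Fano threefold has Fano index $\leq66$}, arXiv:2508.16364.
\bibitem[JLL]{JLL} C. Jiang, H. Liu, J. Liu, \emph{Optimal upper bound for degrees of canonical Fano threefolds of Picard number one}, arXiv:2501.16632.
\bibitem[JZZ]{JZZ} C. Jiang, T. Zhang, Y. Zou, \emph{A canonical Fano threefold has degree $\leq72$}, arXiv:2510.06856.
\bibitem[Ko]{Ko} J. Koll\'ar et al., \emph{Flips and abundance for algebraic threefolds}, Ast\'erisque 211 (1992).
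\bibitem[KM]{KM} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.
\bibitem[La]{Lai} C.-J. Lai, \emph{On anticanonical volumes of weak $\bQ$-Fano terminal threefolds of Picard rank two}, arXiv:2501.12555.
\bibitem[LL]{LL} C.-J. Lai, T.-J. Lee, \emph{A supplement to the anticanonical volumes of weak $\bQ$-Fano threefolds of Picard rank two}, arXiv:2502.19419.
\bibitem[LM]{LM} R. Lazarsfeld, M. Musta\c t\u a, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).
\bibitem[LX]{LX} J. Liu, L. Xiao, \emph{An optimal gap of minimal log discrepancies of threefold non-canonical singularities}, arXiv:1909.08759.
\bibitem[LZ]{LZ} K. Lyu, K. Zhang, \emph{Quantized volume comparison for Fano manifolds, II}, arXiv:2608.17397.
\bibitem[Pr]{Pr} Yu. Prokhorov, \emph{The degree of Fano threefolds with canonical Gorenstein singularities}, Mat. Sb. 196 (2005).
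\bibitem[Re]{Re} M. Reid, \emph{Young person's guide to canonical singularities}, Proc. Sympos. Pure Math. 46 (1987).
\bibitem[To]{To} B. To\"en, \emph{Th\'eor\`emes de Riemann--Roch pour les champs de Deligne--Mumford}, $K$-Theory 18 (1999).
\end{thebibliography}
\end{document}
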